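\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Inv}{Inv}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\bla}{{\boldsymbol\lambda}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\brho}{{\boldsymbol\rho}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Pl}{\mathsf P}
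\newcommand{\pa}{\mathsf p}

\title{A Combinatorial Formula for Wreath Macdonald Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a tableau formula for Haiman's wreath Macdonald polynomials,
for every cyclic group $\ZZ/r$, every core and every quotient. The
polynomial is an explicit hook product times a generating function for
semistandard tableaux, each weighted by one monomial in $q$ and $t$.
When the components of the quotient are hooks, the product cancels and
leaves a finite sum over fillings. The Haglund--Haiman--Loehr formula
is a specialization of this case. We also show that for other
quotients there need not be any sum over fillings whose statistics are,
like theirs, sums over pairs of cells.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Haglund, Haiman and Loehr \cite{HHL} proved that the modified Macdonald
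polynomial $\tilde H_\rho(x;q,t)$ is the sum of
$q^{\inv(\sigma)}t^{\maj(\sigma)}x^\sigma$ over all fillings $\sigma$ of
$\rho$. Their theorem has since been extended to nonsymmetric Macdonald
polynomials \cite{HHL2,BHMPS}, and recently refined to a rule for the
Schur coefficients \cite{GGQZ}.

The $\tilde H_\rho$ are the case $r=1$ of the \emph{wreath Macdonald
polynomials}, which Haiman \cite[\S7.2]{Hai} attached to the groups
$(\ZZ/r)\wr S_n$. Bezrukavnikov and Finkelberg \cite{BF} proved by
geometric methods that these exist and are Schur positive, and Wen
\cite{Wen} found operators that they diagonalize; see the survey
\cite{OS}. The explicit results closest to ours are due to Romero and
Wen. For $r>2$ they give a plethystic formula for the Kostka
coefficients \cite{RW1}, and tableau formulas for Pieri coefficients,
with weights in $\QQ(q,t)$, from which monomial expansions can be
computed \cite{RW2}. As far as we know, no formula in terms of
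statistics has been available for $r>1$. We prove one here
(Theorem~\ref{t:main}). Its consequences and limits are as follows.

(i) We check the defining axioms directly, so the existence of wreath
Macdonald polynomials follows without geometry or quantum toroidal
algebras.

(ii) Up to the hook product, every wreath Macdonald polynomial is a sum
of products of LLT polynomials in the parameter $qt$, with monomial
coefficients (\S\ref{LLT}). Even for $r=1$ this differs from the
expansion in \cite{HHL}, where the LLT parameter is $q$. At $qt=1$ the
sum collapses to a product of Schur functions, a case studied in
\cite{MT}.

(iii) If every component of the quotient is a hook, the formula becomes
a subtraction-free sum over fillings, with finitely many terms for each
monomial. For arbitrary quotients it becomes a finite combination of such
sums (\S\ref{finite}).

(iv) Every $\tilde H_\rho$ is obtained by setting all but one alphabet
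to zero in a wreath Macdonald polynomial whose quotient consists of
columns. Our formula then turns, term by term, into that of \cite{HHL}
(\S\ref{classical}).

(v) One would like the first statement in (iii) to hold for all
quotients. With statistics that are sums over pairs of cells, as in
\cite{HHL}, this is false (\S\ref{square}). We have not found a finite
subtraction-free formula with more complicated statistics. In
particular, outside the hook case we do not reprove the positivity theorem
of \cite{BF}.

We now give the definition. Symmetric function notation and plethystic
brackets are as in \cite{HHL}. Diagrams are French, $(a,b)$ is the cell
in row $a$ and column $b$, and $\chi(P)$ is $1$ or $0$ according as $P$ is
true or false. Fix $r\ge1$ and integers
$\delta_0,\dots,\delta_{r-1}$ that are pairwise incongruent modulo $r$. A
multipartition $\bmu=(\mu^{(0)},\dots,\mu^{(r-1)})$ has the set of
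\emph{beads}
\[
M(\bmu)=\{\delta_i+r(\mu^{(i)}_a-a): 0\le i<r,\ a\ge1\}.
\]
The other integers are \emph{holes}. There is a unique partition $\mu$
such that $M(\bmu)$ is a translate of $\{\mu_a-a:a\geq1\}$, and the
translation depends only on $\delta$. The $r$-quotient of $\mu$ is
$\bmu$, while $\delta$ records the $r$-core and the numbering of the
components. For multipartitions of the same size, $\bla\le\bmu$ means
$\lambda\le\mu$ in dominance order.

Take alphabets $X^{(j)}=x_{j,1}+x_{j,2}+\cdots$ for $j\in\ZZ/r$, and put
$s_\bla=\prod_j s_{\lambda^{(j)}}[X^{(j)}]$. Let $\Pl_\zeta$ be the
plethystic substitution $X^{(j)}\mapsto X^{(j)}-\zeta X^{(j+1)}$. The
wreath Macdonald polynomial $H_\bmu$, of degree $n=|\bmu|$, is defined by
\begin{align*}
&\text{(T1)}\quad \Pl_qH_\bmu\in\QQ(q,t)\{s_\bla:\bla\ge\bmu\},\\
&\text{(T2)}\quad \Pl_{1/t}H_\bmu\in\QQ(q,t)\{s_\bla:\bla\le\bmu\},\\
&\text{(N)}\quad\ \text{the coefficient of $x_{0,1}^n$ in $H_\bmu$ is $1$.}
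\end{align*}
This is the definition in \cite{OS,RW2} after the renumbering
$j\mapsto-j$. Authors number the components of the quotient in different
ways, and our freedom in $\delta$ covers all of them.

The formula is stated in \S\ref{formula} and proved in
\S\S\ref{LLT}--\ref{proof}. The plan of verifying the axioms through an
LLT expansion comes from \cite{HHL}. In place of the two sign-reversing
involutions used there, we use one identity in the $q$-wedge algebra of
Kashiwara, Miwa and Stern \cite{KMS}. The shape of the formula was
suggested by Griffeth's bases of standard modules for cyclotomic
Cherednik algebras \cite{Gri} and by the grading on Webster's cylindrical
diagram algebras \cite{Web}. Neither is used in the proof.

\section{The formula}\label{formula}

Throughout, $\tau=qt$. A \emph{tuple} is a sequence
$\bnu=(\nu^{(0)},\dots,\nu^{(N-1)})$ of skew diagrams, together with real
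\emph{offsets} $\epsilon_0,\dots,\epsilon_{N-1}$ that are pairwise
incongruent modulo $r$. A cell $u=(a,b)$ of $\nu^{(p)}$ has \emph{content}
$c(u)=\epsilon_p+r(b-a)$. We say that $u$ \emph{attacks} $v$, and write
$u\to v$, in three situations:
\begin{itemize}
\item[(a)] $u,v$ lie in different shapes and $0<c(v)-c(u)<r$;
\item[(b)] $u,v$ lie in one shape, $c(v)=c(u)$, and $v$ is in a higher row;
\item[(c)] $u,v$ lie in one shape, $c(v)=c(u)+r$, and $v$ is in a lower row.
\end{itemize}
In case (b), $v$ is strictly above and to the right of $u$. In case (c),
$v$ is strictly below and weakly to the left of $u$.

We regard $\bmu$ as a tuple with offsets $\delta_i$, and write $i(u)=i$
for $u\in\mu^{(i)}$. For an integer $j$, with $\delta_j$ read modulo $r$ in
the subscript, set
\[
\theta_j(u)=\begin{cases} q&\text{if $c(u)\ge\delta_j$},\\
t^{-1}&\text{if $c(u)<\delta_j$}.\end{cases}
\]
For functions $k\colon\bmu\to\ZZ_{\ge0}$ and $h\colon\bmu\to\RR$ on the
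cells, put
\[
\Theta(k)=\prod_u\theta_1(u)\theta_2(u)\cdots\theta_{k(u)}(u),\qquad
I(h)=\sum_{u\to v}\Bigl\lceil\frac{h(u)-h(v)}r\Bigr\rceil .
\]

Our letters are the pairs $(k,w)\in\ZZ_{\ge0}\times\ZZ_{>0}$, in
lexicographic order. Any assignment $T(u)=(k(u),w(u))$ of letters to the
cells of $\bmu$ has the statistics
\begin{align*}
\inv(T)&=I(k)+\#\{u\to v: k(u)\equiv k(v)\ (\mathrm{mod}\ r),\ w(u)>w(v)\},\\
\wt(T)&=\Theta(k)\,(qt)^{\inv(T)},\qquad\qquad
x^T=\prod_u x_{k(u)\bmod r,\;w(u)} .
\end{align*}
One may picture the letters winding around a circle made of $r$ arcs, one
for each alphabet. Then $\inv(T)$ is the net number of times that a cell
overtakes a cell it attacks.

\begin{defn}
A \emph{tableau} of shape $\bmu$ is an assignment $T$ that is
semistandard on each component and has $k(u)\ge i(u)$ for all $u$. Put
\[
F_\bmu=\sum_{T}\wt(T)\,x^T ,
\]
the sum being over all tableaux of shape $\bmu$. Let $T_0$ be the tableau
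whose entries in row $a$ are $(r(a-1),1)$ in $\mu^{(0)}$ and $(ra,1)$ in
the other components.
\end{defn}

Since $t^{-1}=q\tau^{-1}$, the weight $\wt(T)$ is $q^{\sum k(u)}$ times a
power of $\tau$. Thus the coefficients of $F_\bmu$ lie in the field
$K=\QQ(\tau)((q))$, which contains $\QQ(q,t)$. Let $\mathcal H$ be the set
of cells of the partition $\mu$ whose hook length is divisible by $r$.

\begin{thm}\label{t:main}
For all $r$, $\delta$ and $\bmu$, the conditions \textup{(T1), (T2), (N)}
have a unique solution, namely
\[
H_\bmu=\frac1{\wt(T_0)}\prod_{\square\in\mathcal H}
\bigl(1-q^{\arm(\square)+1}t^{-\leg(\square)}\bigr)\;\sum_T\wt(T)\,x^T .
\]
\end{thm}

\section{LLT expansion and symmetry}\label{LLT}

For a tuple $\bnu$ define
\[
G_\bnu[X]=\sum_S\tau^{\#\{u\to v\,:\,S(u)>S(v)\}}x^S,
\]
where $S\colon\bnu\to\ZZ_{>0}$ is semistandard on each shape. Pairs of type
(b) are never counted, and pairs of type (c) are always counted. Up to the
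resulting power of $\tau$, this is the polynomial of Lascoux, Leclerc and
Thibon \cite{LLT} in the form used in \cite{HHL}; our $c(u)/r$ plays the
role of $\beta(u)$ in \cite[\S10]{HHL}. We need two facts from that
section. First, $G_\bnu$ is symmetric. Second, by the expansion in super
tableaux with only negative letters,
\begin{equation}\label{e:minus}
G_\bnu[-Y]=(-1)^{|\bnu|}\sum_S\tau^{\#\{u\to v\,:\,S(u)\ge S(v)\}}y^S,
\end{equation}
where now $S$ increases strictly along rows and weakly up columns.

An \emph{ideal} of $\bnu$ is a set $\alpha$ of cells that is closed under
moving left or down within each shape. Put
\[
d(\alpha)=\#\{u\to v: u\notin\alpha,\ v\in\alpha\}.
\]
Placing the letters of $X$ before those of $X'$, we get
\begin{equation}\label{e:coproduct}
G_\bnu[X+X']=\sum_\alpha\tau^{d(\alpha)}G_\alpha[X]\,G_{\bnu\setminus\alpha}[X'].
\end{equation}

A \emph{height function} is a map $h\colon\bmu\to\frac12\ZZ$ that increases
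weakly along rows and columns and satisfies $h(u)\ge i(u)$. Let
$\mathcal R$ be the set of integer-valued height functions. For
$k\in\mathcal R$, the skew diagrams
\[
\nu_{i,y}=\{u\in\mu^{(i)}:k(u)=y\}\qquad(y\ge i)
\]
are the \emph{pieces} of $k$. For $0\le j<r$, let $\bnu_j(k)$ consist of the
partition diagram $\nu_{j,j}$, listed first even if it is empty, and all
other nonempty pieces with $y\equiv j \pmod r$. Choose $\eta>0$ with
$\eta\max k<1$, and give $\nu_{i,y}$ the offset $\delta_i+\eta(y-i)$.

\begin{lemma}\label{l:offsets}
These offsets make $\bnu_j(k)$ a tuple, whose attack relation is the
restriction of that of $\bmu$. A cell $v$ of $\bnu_j(k)$ outside
$\nu_{j,j}$ has new content greater than $\delta_j$ if $\theta_j(v)=q$, and
less than $\delta_j$ otherwise.
\end{lemma}

\begin{proof}
The old contents are integers, and each is raised by an amount in
$[0,1)$. This amount is positive outside $\nu_{j,j}$, and it differs for
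different pieces of one component. So the offsets are incongruent, the
last assertion holds, and attacks between different components or within
one piece are unchanged.

Let $u,v$ lie in different pieces of one component, and let $c$ be the old
content. In $\bnu_j(k)$ we have $u\to v$ exactly when $c(v)=c(u)$ and
$k(v)>k(u)$, or $c(v)=c(u)+r$ and $k(v)<k(u)$. Two cells on equal or
adjacent diagonals are comparable in the coordinatewise order, and $k$ is
weakly increasing. Hence these conditions are (b) and (c).
\end{proof}

Collecting the tableaux with a given $k$ now yields the following
expansion. It shows that $F_\bmu$ is symmetric in each alphabet.

\begin{prop}\label{p:LLT}
$\displaystyle F_\bmu=\sum_{k\in\mathcal R}\Theta(k)\,\tau^{I(k)}
\prod_{j=0}^{r-1}G_{\bnu_j(k)}[X^{(j)}].$
\end{prop}

\section{Triangularity from $q$-wedges}\label{wedges}

In this section $\bnu$ is a tuple whose first shape $\nu^{(0)}$ is a
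partition diagram, possibly empty, with offset $\epsilon=\epsilon_0$.
Summing over the ideals $\alpha$ that are disjoint from $\nu^{(0)}$, define
\begin{align*}
L^+_\bnu[Y]&=\sum_\alpha\tau^{d(\alpha)+\#\{v\in\alpha\,:\,c(v)<\epsilon\}}
G_\alpha[-Y]\,G_{\bnu\setminus\alpha}[Y],\\
L^-_\bnu[Y]&=\sum_\alpha\tau^{d(\alpha)-\#\{v\in\alpha\,:\,c(v)>\epsilon\}}
G_\alpha[-Y]\,G_{\bnu\setminus\alpha}[Y].
\end{align*}
For any tuple and any function $\varphi\colon\RR\to\RR$, put
\[
E_\varphi(\bnu)=\sum_{u\in\bnu}\bigl(\varphi(c(u))-\varphi(c(u)-r)\bigr).
\]

\begin{prop}\label{p:local}
Let $\varphi$ be convex, and regard a partition $\lambda$ as a one-shape
tuple with offset $\epsilon$. If $s_\lambda$ occurs in $L^+_\bnu$, then
$E_\varphi(\bnu)\le E_\varphi(\lambda)$. If $s_\lambda$ occurs in
$L^-_\bnu$, then $E_\varphi(\bnu)\ge E_\varphi(\lambda)$.
\end{prop}

A pair of type (b) contributes to no term of $L^\pm_\bnu$. A pair of type
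(c) contributes exactly one factor $\tau$ to every term, either through
$d(\alpha)$ or through one of the two LLT polynomials. We therefore discard
both types for the rest of this section, and write $A(\bnu)$ for the number
of pairs of type (a). By adding an empty shape we may assume $N\ge2$.

\subsection{The wedge algebra}
Let $P$ be the union of the cosets $\epsilon_p+r\ZZ$, and let $\kappa$ be an
indeterminate with $\kappa^{-2}=\tau$. Consider the $\QQ(\kappa)$-algebra with
generators $\psi_a$ for $a\in P$ and the following relations. If
$a\equiv b \pmod r$, then $\psi_a\psi_b=-\psi_b\psi_a$. If $a<b$ are
incongruent, and $b=b_0>b_1>\dots>b_m=a$ are the points of $[a,b]$
congruent to $a$ or $b$, then
\begin{equation}\label{e:straighten}
\psi_a\psi_b=\kappa\,\psi_b\psi_a+(\kappa^2-1)\sum_{0<j<m/2}\kappa^{j-1}
\psi_{b_j}\psi_{b_{m-j}} .
\end{equation}
After an order-preserving identification of $P$ with $\ZZ$, this is the
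$q$-wedge algebra of \cite{KMS}, with their $n$ and $q$ equal to $N$ and
$-\kappa$. We use two results from that paper.

\begin{itemize}
\item For finite $B\subset P$, let $\ket B$ be the product of the $\psi_b$,
$b\in B$, in decreasing order. These products form a basis
\cite[Prop.~1.3]{KMS}.
\item Let $y'_i$ add $r$ to the $i$th index of a word in the generators.
Symmetric polynomials in $y'_1,\dots,y'_\ell$ preserve the relations, and so
act on the degree $\ell$ part of the algebra \cite[\S2.1]{KMS}.
\end{itemize}
Let $\Omega[Y]$ act in degree $\ell$ by $\prod_{w}\prod_{i\le \ell}(1-y_wy'_i)^{-1}$.
Its inverse is $\Omega[-Y]$, and its product form shows that
\begin{equation}\label{e:mult}
\Omega[Y](fg)=(\Omega[Y]f)\,(\Omega[Y]g).
\end{equation}

Each term in the sum in \eqref{e:straighten} replaces $a,b$ by two indices
strictly between them, with the same sum and the same pair of cosets.
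Consequently, if $\ket D$ occurs in $\psi_{a_1}\cdots\psi_{a_\ell}$, then $D$
lies between the least and the greatest $a_i$, has as many points in each
coset as the word does, and satisfies
\begin{equation}\label{e:convex}
\sum_{x\in D}\varphi(x)\le\sum_i\varphi(a_i)\qquad\text{for all convex $\varphi$.}
\end{equation}
In particular the sum of the indices is preserved.

Fix lengths $\ell_p\ge0$. For partitions $\bpi=(\pi^{(p)})$ such that
$\pi^{(p)}$ has at most $\ell_p$ rows, let
\[
B(\bpi)=\{\epsilon_p+r(\pi^{(p)}_a-a):1\le a\le\ell_p,\ 0\le p<N\}.
\]
Adding a cell $u$ to $\bpi$ moves one bead of $B(\bpi)$ from $c(u)-r$ to
$c(u)$. For a set $\gamma$ of cells put
\[
\beta(B,\gamma)=\sum_{u\in\gamma}\#\bigl(B\cap(c(u)-r,c(u))\bigr).
\]
The next lemma is a form of the Fock space description of LLT polynomials
\cite{LLT,LT}. We prove it because the exact power of $\kappa$ matters.

\begin{lemma}\label{l:Pieri}
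With $B=B(\bpi)$, and summing over $\brho\supseteq\bpi$ with the same bounds on
the numbers of rows,
\[
\Omega[\pm Y]\ket B=\sum_\brho\kappa^{A(\brho/\bpi)+\beta(B,\brho/\bpi)}
G_{\brho/\bpi}[\pm Y]\,\ket{B(\brho)} .
\]
\end{lemma}

\begin{proof}
It suffices to treat $\Omega[-Y]=\prod_w\sum_m(-y_w)^me_m(y')$. The operator
$e_m(y')$ raises $m$ distinct beads by $r$. In each resulting word, two
indices that are out of order differ by less than $r$, so they
$\kappa$-commute by \eqref{e:straighten}. A word with a repeated index is
therefore zero. The other words correspond to adding a vertical strip to
each shape. Sorting such a word gives one factor $\kappa$ each time a raised
bead passes an unraised one.

Applying these operators for $w=1,2,\dots$ in turn, we get a sum over the
row-strict tableaux $S$ of \eqref{e:minus}. When the cell $u$ is added, the
number of unraised beads passed is
\[
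\beta(B,\{u\})+\#\{v: v\to u,\ S(v)<S(u)\}-\#\{v: u\to v,\ S(v)\le S(u)\}.
\]
Here the second term counts beads that entered $(c(u)-r,c(u))$ at an
earlier step, and the third counts beads that left at this step or earlier.
Summing over $u$ gives
\[
\beta(B,\brho/\bpi)+A(\brho/\bpi)-2\,\#\{u\to v:S(u)\ge S(v)\},
\]
and \eqref{e:minus} finishes the proof.
\end{proof}

\begin{lemma}\label{l:vacuum}
Let $C=\{\epsilon-r,\epsilon-2r,\dots,\epsilon-\ell r\}$. If $B$ is disjoint from
$\epsilon+r\ZZ$ and all its elements exceed $\min C$, then
\[
\ket B\ket C=\kappa^{f(B)}\ket{B\cup C},\qquad
f(B)=\#\{(b,x)\in B\times C:b<x\}.
\]
\end{lemma}

\begin{proof}
Take $b\in B$, and suppose that $C'=\{x\in C:x>b\}$ is nonempty. If $\ket D$
occurs in $\psi_b\ket{C'}$, then $D$ lies in $[b,\max C]$ and has $|C'|$
points in the coset $\epsilon+r\ZZ$. So $D\supset C'$, and comparing sums gives
$D=C'\cup\{b\}$. The terms of the sum in \eqref{e:straighten} strictly lower
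the sum of the squares of the indices, so they cannot contribute to this
$D$. Hence $\psi_b\ket{C'}=\kappa^{|C'|}\ket{C'}\psi_b$. Apply this to the
elements of $B$ in increasing order.
\end{proof}

\subsection{Proof of Proposition~\ref{p:local}}
Write $\nu^{(p)}=\rho^{(p)}/\pi^{(p)}$, with $\pi^{(0)}=\emptyset$, and take
the $\ell_p$ large enough to accommodate $\brho$. Let $B$ be the part of $B(\bpi)$
outside the coset $\epsilon+r\ZZ$. Take $\ell=\ell_0\ge|\bnu|$ so large that
$\epsilon-\ell r$ is less than every element of $B$. Put
\[
C_\lambda=\{\epsilon+r(\lambda_a-a):1\le a\le\ell\},\qquad C=C_\emptyset .
\]
By \eqref{e:mult} and the one-shape case of Lemma~\ref{l:Pieri},
\begin{equation}\label{e:key}
\Omega[Y]\Bigl(\bigl(\Omega[-Y]\ket B\bigr)\ket C\Bigr)
=\ket B\,\bigl(\Omega[Y]\ket C\bigr)=\sum_\lambda s_\lambda[Y]\,\ket B\ket{C_\lambda}.
\end{equation}
We compare the coefficients of $\ket{B(\brho)}$ on the two sides.

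By Lemmas~\ref{l:Pieri} and \ref{l:vacuum}, the coefficient on the left is a
sum over the ideals $\alpha$ of $\bnu$ disjoint from $\nu^{(0)}$. Let $B_\alpha$
be the result of adding $\alpha$ to $B$. The term indexed by $\alpha$ is
$G_\alpha[-Y]G_{\bnu\setminus\alpha}[Y]$ times $\kappa$ to the power
\begin{equation}\label{e:exponent}
A(\alpha)+\beta(B,\alpha)+f(B_\alpha)+A(\bnu\setminus\alpha)
+\beta(B_\alpha\cup C,\bnu\setminus\alpha).
\end{equation}
Put $d=d(\alpha)$, $d'=\#\{v\to u:v\in\alpha,\ u\notin\alpha\}$ and
$g=\#\{v\in\alpha:c(v)<\epsilon\}$. For $v\in\alpha$, the interval
$(c(v)-r,c(v))$ contains one point of $C$ if $c(v)<\epsilon$, and none
otherwise. Therefore
\begin{align*}
f(B_\alpha)&=f(B)-g,&
\beta(C,\bnu\setminus\alpha)&=\beta(C,\bnu)-g,\\
A(\alpha)+A(\bnu\setminus\alpha)&=A(\bnu)-d-d',&
\beta(B_\alpha,\bnu\setminus\alpha)&=\beta(B,\bnu\setminus\alpha)+d'-d .
\end{align*}
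So \eqref{e:exponent} equals $A(\bnu)+\beta(B\cup C,\bnu)+f(B)-2d-2g$. The
coefficient on the left of \eqref{e:key} is thus a power of $\kappa$ times
$L^+_\bnu[Y]$.

It follows that if $s_\lambda$ occurs in $L^+_\bnu$, then $\ket{B(\brho)}$
occurs in $\ket B\ket{C_\lambda}$. Apply \eqref{e:convex} and subtract
$\sum_{x\in B\cup C}\varphi(x)$ from both sides. The result is
$E_\varphi(\bnu)\le E_\varphi(\lambda)$.

For the second assertion, form $\bnu^*$ by transposing every shape and
negating every offset. This negates contents and reverses attacks. By
\eqref{e:minus} we have
$\omega G_\bnu(Y;\tau)=\tau^{A(\bnu)}G_{\bnu^*}(Y;\tau^{-1})$. Since
\[
A(\alpha)+A(\bnu\setminus\alpha)+d(\alpha)=A(\bnu)-d(\alpha^*),
\]
we obtain $\omega L^-_\bnu(Y;\tau)=\tau^{A(\bnu)}L^+_{\bnu^*}(Y;\tau^{-1})$.
Finally, $\varphi^*(x)=\varphi(-x-r)$ is convex, and
$E_{\varphi^*}(\bnu^*)=-E_\varphi(\bnu)$ for every tuple. So the second
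assertion follows from the first, applied to $\bnu^*$ and $\varphi^*$. \qed

\section{Proof of the formula}\label{proof}

\subsection{The conditions (T1) and (T2)}

\begin{lemma}\label{l:regroup}
With the sign $+$ for $\zeta=q$ and the sign $-$ for $\zeta=t^{-1}$,
\[
\Pl_\zeta F_\bmu=\sum_{k\in\mathcal R}\Theta(k)\,\tau^{I(k)}
\prod_{j=0}^{r-1}L^\pm_{\bnu_j(k)}[X^{(j)}].
\]
\end{lemma}

\begin{proof}
Apply $\Pl_\zeta$ to Proposition~\ref{p:LLT}, and expand each factor by
\eqref{e:coproduct} with $X=X^{(j)}$ and $X'=-\zeta X^{(j+1)}$. Encode the
chosen ideals by a function $h$ that equals $k$ on them and $k+\frac12$
elsewhere. Each height function $h$ arises exactly once. The summand of
$I(h)$ for a pair $u\to v$ exceeds that of $I(k)$, by one, exactly when
$k(u)\equiv k(v) \pmod r$ and $u$ is raised but $v$ is not. Otherwise the two
summands are equal. Thus $I(h)$ absorbs the exponents $d$ of
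\eqref{e:coproduct}, and
\[
\Pl_\zeta F_\bmu=\sum_h\Theta(\lfloor h\rfloor)\,\zeta^{|\alpha|}\,\tau^{I(h)}
\prod_jG_{\{h\equiv j-1/2\}}[-X^{(j)}]\;G_{\{h\equiv j\}}[X^{(j)}].
\]
Here $\alpha$ is the set of cells where $h\notin\ZZ$. In each $G$, the shapes
are the level sets of $h$ in the components, and the attack relation is
inherited from $\bmu$.

Now group the terms by rounding up, and write $k=\lceil h\rceil\in\mathcal R$.
For fixed $k$, the possible $h$ correspond to independent choices of ideals
$\alpha_j=\alpha\cap\bnu_j(k)$. The condition $h(u)\ge i(u)$ says exactly that
$\alpha_j$ is disjoint from $\nu_{j,j}$. As before, $I(h)=I(k)+\sum_jd(\alpha_j)$.
Moreover,
\[
\Theta(\lfloor h\rfloor)\,\zeta^{|\alpha|}
=\Theta(k)\prod_j\prod_{v\in\alpha_j}\frac{\zeta}{\theta_j(v)} .
\]
For $\zeta=q$, the fraction is $\tau$ if $\theta_j(v)=t^{-1}$ and $1$ otherwise.
For $\zeta=t^{-1}$, it is $\tau^{-1}$ if $\theta_j(v)=q$ and $1$ otherwise. By
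Lemma~\ref{l:offsets}, these are the weights in the definition of $L^\pm$.
\end{proof}

\begin{prop}\label{p:triangular}
The series $F_\bmu$ satisfies \textup{(T1)} and \textup{(T2)} with coefficients
in $K$. The coefficient of $s_\bmu$ in $\Pl_qF_\bmu$ is a Laurent monomial in $q,t$.
\end{prop}

\begin{proof}
Suppose that $s_\bla$ occurs in the term of $\Pl_qF_\bmu$ indexed by $k$. This
term does not depend on $\eta$. By Proposition~\ref{p:local}, for all small
$\eta>0$ and all convex $\varphi$,
\begin{equation}\label{e:ineq}
\sum_jE_\varphi(\bnu_j(k))\le E_\varphi(\bla).
\end{equation}
Letting $\eta\to0$ gives $E_\varphi(\bmu)\le E_\varphi(\bla)$.

List $M(\bmu)$ as $b_1>b_2>\cdots$ and $M(\bla)$ as $b'_1>b'_2>\cdots$. Take
$\varphi(x)=\max(x-b'_m,0)$. Then $E_\varphi(\bmu)$ and $E_\varphi(\bla)$ differ
from $\sum_a\varphi(b_a)$ and $\sum_a\varphi(b'_a)$ by the same constant. Hence
\[
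\sum_{a\le m}(b_a-b'_m)\le\sum_a\varphi(b_a)\le\sum_a\varphi(b'_a)
=\sum_{a\le m}(b'_a-b'_m)
\]
for every $m$, which says that $\bmu\le\bla$. This proves (T1). The same
argument with $L^-$, and with $\bla$ and $\bmu$ exchanged in the last step,
proves (T2).

If $\bla=\bmu$, then \eqref{e:ineq} with $\varphi(x)=x^2$ reads
$2r\eta\sum_u(k(u)-i(u))\le0$. So only the height function $k(u)=i(u)$
contributes. For it, $\bnu_j(k)$ is the single shape $\mu^{(j)}$, and the term is
a monomial times $s_\bmu$.
\end{proof}

It follows that the $F_\bla$ of degree $n$ form a basis over $K$. The maps
$\Pl_\zeta$ are invertible, since on the span of the $r$ power sums of degree $m$
the determinant is $1-\zeta^{mr}$. By counting dimensions, the solutions of
(T1) over $K$ are spanned by the $F_\bla$ with $\bla\ge\bmu$. Likewise, the
solutions of (T2) are spanned by those with $\bla\le\bmu$. The common
solutions therefore form the line $KF_\bmu$. The two conditions are linear
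equations over $\QQ(q,t)$, so this line is defined over $\QQ(q,t)$. It remains to
compute the coefficient of $x_{0,1}^n$ in $F_\bmu$.

\subsection{The condition (N)}
Adding $r$ to $k(u)$, for a single cell $u$, multiplies the weight of any
assignment of letters by
\begin{equation}\label{e:z}
z_u=\theta_1(u)\cdots\theta_r(u)\;\tau^{\#\{v\,:\,u\to v\}-\#\{v\,:\,v\to u\}} .
\end{equation}

\begin{lemma}\label{l:z}
The monomial $z_u$ is the product, over the integers $p$ with
$c(u)-r\le p<c(u)$, of $q$ if $p$ is a hole and $t^{-1}$ if $p$ is a bead of
$M(\bmu)$.
\end{lemma}

\begin{proof}
We have $z_u=q^r\tau^{-e_0-\dots-e_{r-1}}$, where
\[
e_j=\chi(c(u)<\delta_j)+\#\{v\in\mu^{(j)}:v\to u\}-\#\{v\in\mu^{(j)}:u\to v\}.
\]
Let $p$ be the integer in the stated range that is congruent to $\delta_j$. We
must show that $e_j=\chi(p\in M(\bmu))$. Write $n(p)$ for the number of cells of
content $p$. Since each cell $v$ moves a bead from $c(v)-r$ to $c(v)$,
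\begin{equation}\label{e:bead}
\chi(p\in M(\bmu))=\chi(p<\delta_j)+n(p)-n(p+r).
\end{equation}
If $j\ne i(u)$, the three terms of $e_j$ equal the three terms of
\eqref{e:bead}.

Suppose that $j=i(u)$, so that $p=c(u)-r$. Write $u=(a,b)$ and $m=\min(a,b)$.
Counting pairs of types (b) and (c), we find
\[
e_j=\chi(b<a)+\bigl(m-1+n(p)-\min(a,b-1)\bigr)-\bigl(n(p+r)-m+\min(a-1,b)\bigr).
\]
Now $\min(a,b-1)=m-\chi(b\le a)$ and $\min(a-1,b)=m-\chi(a\le b)$. So
$e_j=\chi(b\le a)+n(p)-n(p+r)$, which is again \eqref{e:bead}.
\end{proof}

Recall the standard bijection between the cells of $\bmu$ and $\mathcal H$. The
hook of $u\in\mu^{(i)}$ has one cell of each content $p+r,p+2r,\dots,p'$, where
$p$ is a hole and $p'$ is a bead. The pair $(p,p')$ determines a cell
$\square\in\mathcal H$, whose arm and leg are the numbers of holes and of beads
strictly between $p$ and $p'$. Lemma~\ref{l:z} gives
\begin{equation}\label{e:hook}
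\prod_{v\in\operatorname{hook}(u)}z_v=q^{\arm(\square)+1}t^{-\leg(\square)} .
\end{equation}

The tableaux with $x^T=x_{0,1}^n$ are obtained from $T_0$ by adding $r\pi(u)$ to
$k(u)$, where $\pi$ is an arbitrary reverse plane partition on each component.
Such a tableau has weight $\wt(T_0)\prod_uz_u^{\pi(u)}$. Gansner's theorem
\cite{Gan} states that if $z_u$ depends only on the diagonal of $u$, then the sum
over the reverse plane partitions of a partition diagram is
\[
\sum_\pi\prod_uz_u^{\pi(u)}=\prod_u\Bigl(1-\prod_{v\in\operatorname{hook}(u)}z_v\Bigr)^{-1}.
\]
The hypothesis holds by Lemma~\ref{l:z}. By \eqref{e:hook}, the coefficient of
$x_{0,1}^n$ in $F_\bmu$ is
\[
\wt(T_0)\prod_{\square\in\mathcal H}\bigl(1-q^{\arm(\square)+1}t^{-\leg(\square)}\bigr)^{-1}.
\]
This completes the proof of Theorem~\ref{t:main}. \qed

\section{Sums over fillings and the hook case}\label{finite}

A \emph{filling} of $\bmu$ is an arbitrary assignment $\sigma$ of letters
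$(k,w)$ with $0\le k<r$. Any assignment $T$ comes from a unique filling
$\sigma$ by adding $rm(u)$ to each $k(u)$, with $m(u)\ge0$. Then $x^T=x^\sigma$ and
$\wt(T)=\wt(\sigma)\prod_uz_u^{m(u)}$.

Read the cells by increasing content, and by increasing row when contents are
equal. Write $u<_Tv$ if $T(u)<T(v)$, or if $T(u)=T(v)$ and $u$ is read before $v$.
Then $T$ is semistandard exactly when $<_T$ increases along rows and up columns.

Suppose that each nonempty component is made into a tree, rooted at its cell
$(1,1)$, by a parent function $\pa$. Let $Z_u$ be the product of the $z_v$ over
$u$ and its descendants. A root $u$ is a \emph{descent} of $\sigma$ if
$k(u)<i(u)$. Any other cell $u$ is a descent if $u<_\sigma\pa(u)$. Put
\[
C_\pa=\frac1{\wt(T_0)}\sum_\sigma\wt(\sigma)\prod_{u\in\Des(\sigma)}Z_u\;x^\sigma .
\]

\begin{thm}\label{t:finite}
\textup{(i)} Suppose that each $\mu^{(i)}$ is a hook or is empty, and let
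$\pa(u)$ be the neighbor of $u$ to the left or below. Then $H_\bmu=C_\pa$, and
$Z_u$ is the monomial \eqref{e:hook}.

\textup{(ii)} For arbitrary $\bmu$, let $S$ run over the sequences of standard
tableaux, one for each component. Let $\pa_S(u)$ be the cell of the same
component that holds the entry $S(u)-1$. Then
\[
H_\bmu=\sum_S\frac{\prod_{\square\in\mathcal H}
\bigl(1-q^{\arm(\square)+1}t^{-\leg(\square)}\bigr)}{\prod_u(1-Z_u)}\;C_{\pa_S},
\]
where $Z_u$ is computed from $\pa_S$.
\end{thm}

\begin{proof}
This is Stanley's argument for $P$-partitions. Consider the assignments $T$ with
$k(u)\ge i(u)$ at the roots and $\pa(u)<_Tu$ elsewhere. In terms of $\sigma$ and
$m$, the conditions are
\[
m(u)-m(\pa(u))\ge\chi(u\in\Des(\sigma)),
\]
with $m(\pa(u))$ read as $0$ at a root. Summing geometric series in these
differences, we see that the generating function of such $T$ is
$\wt(T_0)\,C_\pa/\prod_u(1-Z_u)$.

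In case (i), these assignments are exactly the tableaux. The descendants of $u$,
together with $u$, form its hook, so the denominator cancels the hook product in
Theorem~\ref{t:main}. In case (ii), each tableau $T$ occurs for exactly one $S$,
the one given by the order $<_T$ on each component.
\end{proof}

\begin{example}
Take $r=2$, $\delta=(0,1)$ and $\bmu=((1),(1))$, so that $\mu=(2,2)$. The two
cells $u\to v$ have $z_u=q^2$ and $z_v=q/t=\wt(T_0)$. Part (i) gives
\[
H_\bmu=(s_2+qt\,s_{11})[X^{(0)}]+(q+t)\,s_1[X^{(0)}]\,s_1[X^{(1)}]
+(s_2+qt\,s_{11})[X^{(1)}].
\]
\end{example}

\section{Haglund--Haiman--Loehr specialization}\label{classical}

In this section $\Inv$, $\Des$, $\inv$, $\maj$, $\arm$ and $\leg$ refer to a
partition $\rho$ and have the meanings given in \cite[\S2]{HHL}. Thus a descent is
a cell whose entry exceeds the entry below it, and
\[
\inv(\sigma)=|\Inv(\sigma)|-\sum_{u\in\Des(\sigma)}\arm(u),\qquad
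\maj(\sigma)=\sum_{u\in\Des(\sigma)}(\leg(u)+1).
\]

\begin{cor}
Let $r=\rho_1$ and $\delta_i=i$, and let $\mu^{(i)}$ be column $i+1$ of $\rho$. When
$X^{(0)}=X$ and the other alphabets are zero, Theorem~\ref{t:finite}\textup{(i)}
becomes, term by term,
\[
H_\bmu[X,0,\dots,0]=\sum_{\sigma\colon\rho\to\ZZ_{>0}}
(qt)^{\inv(\sigma)}(t^r)^{\maj(\sigma)}x^\sigma .
\]
By \cite[Thm.~2.2]{HHL}, this equals $\tilde H_\rho(x;qt,t^r)$.
\end{cor}

\begin{proof}
Only fillings with $k=0$ survive, and we identify them with fillings of $\rho$. The
cell in row $a$ of $\mu^{(i)}$ has content $i-r(a-1)$. So our reading order is that
of \cite{HHL}, and the pairs of type (a) are the attacking pairs of \cite{HHL}.
There are no pairs of type (b), and the pairs of type (c) are the vertical
neighbors. Hence $\wt(\sigma)=\tau^{|\Inv(\sigma)|+|\Des(\sigma)|}$.

A cell outside row $1$ is a descent in the sense of \S\ref{finite} exactly when
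it is not in $\Des(\sigma)$. Whether a cell in row $1$ is a descent does not depend
on $\sigma$. The constant filling has total weight $1$ by (N), so the term indexed
by $\sigma$ is
\[
\tau^{|\Inv(\sigma)|}\prod_{u\in\Des(\sigma)}(\tau/Z_u)\;x^\sigma .
\]

Let $u$ be in row $a$ of $\mu^{(i)}$. By Lemma~\ref{l:z}, $Z_u$ is a product over
the $r(\leg(u)+1)$ integers $p$ with $i-r\rho'_{i+1}\le p<i-r(a-1)$. The only holes
less than $r$ are the numbers $j-r\rho'_{j+1}$ for $0\le j<r$. Such a hole lies in
our range exactly when $j\ge i$ and $\rho'_{j+1}\ge a$. So the range contains
$\arm(u)+1$ holes, and $\tau/Z_u=\tau^{-\arm(u)}t^{r(\leg(u)+1)}$.
\end{proof}

\section{The $2\times2$ case}\label{square}

In Theorem~\ref{t:finite}(i), as in \cite{HHL}, the exponents of $q$ and $t$ are
\emph{pair statistics}: they are sums of integer-valued functions, each depending
on at most two entries of the filling. This can fail as soon as a component is
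not a hook.

\begin{thm}\label{t:square}
Let $r=5$, $\delta=(0,1,2,-2,-1)$ and
$\bmu=((2,2),\emptyset,\emptyset,\emptyset,\emptyset)$. Thus
$\mu=(8,4,2,2,1,1,1,1)$, which has empty $5$-core. There is no identity
\[
H_\bmu[X,0,0,0,0]=\sum_{\sigma\colon\{1,2,3,4\}\to\ZZ_{>0}}
q^{f(\sigma)}t^{g(\sigma)}x^\sigma
\]
with integer exponents in which $f$ is a pair statistic.
\end{thm}

\begin{proof}
In reading order the cells are $u_1=(2,1)$, $u_2=(1,1)$, $u_3=(2,2)$ and
$u_4=(1,2)$. The attacks are $u_1\to u_2\to u_3\to u_4$. By \eqref{e:z}, the
monomials $z_u$ are
\[
z_-=qt^{-4}\ \text{ for } u_1,\qquad z_0=q^3t^{-2}\ \text{ for } u_2,u_3,\qquad
z_+=q^4t^{-1}\ \text{ for } u_4 .
\]
Consider a tableau in the alphabet $X^{(0)}$. Write $w_a=w(u_a)$, and let $5\pi_a$ be
the amount by which $k(u_a)$ exceeds its value in $T_0$. The tableau conditions are
$\pi_2\ge0$ and
\begin{gather*}
\pi_2-\chi(w_1>w_2)\le\pi_1\le\pi_3-\chi(w_1>w_3),\\
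\pi_2+\chi(w_2>w_4)\le\pi_4\le\pi_3+\chi(w_3>w_4).
\end{gather*}
The weight, divided by $\wt(T_0)$, is
\[
\tau^{\chi(w_1>w_2)+\chi(w_2>w_3)+\chi(w_3>w_4)}\,
z_-^{\pi_1}z_0^{\pi_2+\pi_3}z_+^{\pi_4}.
\]

Take $w\in\{1,2\}^4$, and let $J=\{a:w_a=2\}$. For the following sets $J$, the
allowed $\pi$ form a translate of the set of reverse plane partitions. Each $J$
therefore contributes one monomial to $H_\bmu$:
\[
\begin{array}{c|cc|cccccc}
J&\{4\}&\{1\}&\{3,4\}&\{2,4\}&\{1,4\}&\{2,3\}&\{1,2\}&\{1,3\}\\ \hline
&1&\tau/z_-&1&\tau&\tau/z_-&\tau z_+&\tau z_0z_+&\tau^2/(z_-z_0)
\end{array}
\]
For $J=\{2\}$ and $J=\{3\}$, the power of $\tau$ is $\tau^1$ and
$\pi_2\le\pi_1\le\pi_3$. The entry $\pi_4$ runs over $[\pi_2+1,\pi_3]$ and
$[\pi_2,\pi_3+1]$ respectively. These two ranges together cover the same multiset as
$[\pi_2,\pi_3]$ and $[\pi_2+1,\pi_3+1]$, so the two sets contribute $\tau(1+z_+)$.
Thus the coefficients in $H_\bmu[X,0,0,0,0]$ are
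\begin{align*}
x_1^3x_2\text{ and }x_1x_2^3&:\quad 1+qt+q^5+t^5,\\
x_1^2x_2^2&:\quad 1+qt+q^5+t^5+q^8t^{-2}+q^{-2}t^8 .
\end{align*}

Suppose that a pair statistic $f$ exists. Restrict it to $\{1,2\}$-valued fillings,
view it as a function of the set of positions holding a $2$, and reduce it modulo
$5$. Then $f(\emptyset)=0$. The values of $f$ are $0,0,0,1$ on the singletons,
$0,0,0,1$ on the triples, and $0,0,0,1,3,3$ on the pairs. Since $f$ is a pair
statistic,
\[
f(abc)+f(a)+f(b)+f(c)\equiv f(ab)+f(ac)+f(bc)\pmod 5
\]
for each triple $\{a,b,c\}$. Choose a triple that contains exactly one of the two
pairs with value $3$. The left side is then $0$, $1$ or $2$, while the right side is
$3$ or $4$. This is a contradiction.
\end{proof}

\end{document}
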